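\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\EL}{\mathsf{E}}
\newcommand{\pr}{\mathrm{pr}\,}
\newcommand{\vol}{\,\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[]{On identically conserved tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
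We describe all natural, symmetric, divergence-free $2$-tensors of a pseudo-Riemannian metric, in every dimension $n\geq 2$ and with no restriction on the order. Each one splits canonically into a locally variational tensor and the transgression of an $(n+1)$-form on the space of jets of metrics. The second summand vanishes if the tensor involves at most $n+1$ covariant derivatives per term, and this bound is sharp for $n\geq 4$. We also answer the local form of Takens' question for an arbitrary Lie algebra of symmetries: invariance and conservation laws force a variational principle, in all orders, if and only if the algebra has at most $n$ independent differential invariants.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The left-hand side of a gravitational field equation is a symmetric $2$-tensor, built naturally from the metric, whose divergence vanishes identically. We call such tensors \emph{conserved}. Those of second order were determined by Lovelock \cite{Lo}. In any order, Noether's second theorem provides examples, the Euler--Lagrange tensors of natural Lagrangians. Whether there are others is a special case of a question of Takens \cite{Ta}: if a system of equations is invariant under a Lie algebra of vector fields, each of which generates a conservation law, must it be variational?

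The published answers concern particular algebras, under a bound on the order or on the polynomial degree, see e.g.\ \cite{AP94,AP95,Da,MPV,Ta}. For metrics, Anderson and Pohjanpelto \cite{AP12} proved that conserved tensors of order three are locally variational, and Deser and Pang \cite{DP} reached order six on surfaces. The general case is recorded as open in \cite{DP,Na}. An argument that all conserved tensors are variational is offered in \cite{De}, but that statement needs further hypotheses (Example~\ref{ex:all}). In this paper we determine the conserved tensors of all orders, and we decide Takens' question, locally, for every Lie algebra.

\smallskip

\paragraph{\bf Description of the paper}
Our method has a parallel in the study of higher Dirac structures by Bursztyn, Martinez Alba and Rubio \cite{BMR}. They encode an isotropic subbundle of $TN+\wedge^nT^*N$ by a map $\varepsilon$ with values in a quotient of $\wedge^nT^*N$, and they separate two conditions: isotropy is the pointwise \emph{skewness} of $\varepsilon$, while involutivity includes a \emph{cocycle} equation in a complex of skew forms. The parallel is with the case of a single leaf, where skew maps $TN\to\wedge^nT^*N$ are $(n+1)$-forms $\alpha$ and the cocycle equation is $d\alpha=0$.

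Given a field theory in $n$ independent variables, we take for $N$ a space of differential invariants $u$. To $\alpha$ we attach its {\bf transgression}, the system of equations whose pairing with a variation $h$ is
\begin{equation}\label{eq:intro}
\int \alpha(u'h,D_1u,\ldots,D_nu)\,dx .
\end{equation}
Here $u'$ is the linearization of $u$, and the $D_a$ are the total derivatives. Skewness already produces all the conservation laws, whereas the cocycle equation produces a Lagrangian. The gap between the two leads to three results.

\begin{enumerate}
\item Every conserved tensor is the sum of a locally variational natural tensor and a transgression, and the splitting can be made unique (Theorem~\ref{thm:main}). The locally variational tensors are known \cite{An}, so this gives the general solution of $\nabla_aT^{ab}=0$ among natural tensors.
\item Takens' question has a positive answer for a Lie algebra, in all orders and on all open sets, exactly when the algebra has at most $n$ independent differential invariants (Theorem~\ref{thm:takens}).
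\item A conserved tensor with at most $n+1$ covariant derivatives in each term, and arbitrary smooth dependence on the curvature, is locally variational. For $n\geq4$ this fails with $n+2$ derivatives (Theorem~\ref{thm:threshold}).
\end{enumerate}
We do not determine the least differential order of a non-variational conserved tensor.

In Section~\ref{sec:skew} we define transgression and treat general Lie algebras. Section~\ref{sec:linear} contains the linear theory for metrics. Its main point is that gauge-invariant operators lift to skew forms even across the jets where the covariant derivatives become dependent. Conserved tensors are described in Section~\ref{sec:conserved}, and the bound in (3) is proved in Section~\ref{sec:threshold}.

\smallskip

\paragraph{\bf Notation and conventions}
Functions and forms on jet spaces are smooth and of finite order, and are pulled back to higher jets without comment. We write $P^*$ for the formal adjoint of a differential operator, and $\EL$ for the Euler--Lagrange operator. In each integral at least one variation has compact support. Repeated indices are summed.

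\section{Skew forms and conservation laws}\label{sec:skew}

\subsection{Source forms}
We recall some standard facts, see \cite[Ch.~5]{Ol}. Let $Y\to M$ be a fibred manifold with coordinates $(x^a,z^\sigma)$ and $\dim M=n$. We work on open subsets of the jet spaces $J^kY$.

We identify a contact form $\theta=\theta^I_\sigma(dz^\sigma_I-z^\sigma_{Ia}dx^a)$ with the operator $h\mapsto\theta^I_\sigma D_Ih^\sigma$. Its order and symbol are those of this operator. For a function $u$ we have $du=D_au\,dx^a+u'$. If $V=V^aD_a$ is a total vector field, and $X$ is a vector field on $Y$ with prolongation $\pr X$ and characteristic $Q=Q_X$, then
$$
\Lie_V\theta=V\circ\theta,\qquad \theta(\pr X)=\theta(Q).
$$

A \emph{source form} is a system $\Delta=(\Delta_\sigma)$, paired with variations by $\int h\cdot\Delta\,dx$. It is \emph{locally variational}, i.e., locally of the form $\EL(L)$, if and only if its \emph{Helmholtz operator} $H_\Delta=\Delta'-\Delta'^*$ vanishes. The field $X$ is a \emph{symmetry} of $\Delta$ if
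$$
\Delta'(Q)+Q'^*(\Delta)=0,
$$
which for projectable $X$ is the usual invariance. It \emph{generates a conservation law} if $Q\cdot\Delta$ is locally a total divergence, that is,
$$
\EL(Q\cdot\Delta)=\Delta'^*(Q)+Q'^*(\Delta)=0 .
$$
When one of these two conditions holds, the other is equivalent to
\begin{equation}\label{eq:HQ}
H_\Delta(Q_X)=0 .
\end{equation}
This observation underlies \cite{AP94,AP12,Ta}.

\subsection{Transgression}
A bundle map $\varepsilon:TN\to\wedge^nT^*N$ is \emph{skew} if $i_w\varepsilon(v)=-i_v\varepsilon(w)$, that is, if $\varepsilon(v)=i_v\alpha$ for some $\alpha\in\Omega^{n+1}(N)$. This says that its graph is isotropic. The graph is a higher Dirac structure if, in addition, $d\alpha=0$ \cite[Secs.~3 and 4]{BMR}.

Let $u$ be a map from an open subset of $J^kY$ to $N$.

\begin{definition}
The \emph{transgression} of $\alpha$ along $u$ is the source form $\Delta^\alpha=\theta^*(1)$, where $\theta(h)=\alpha(u'h,D_1u,\ldots,D_nu)$.
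\end{definition}

Thus $\int h\cdot\Delta^\alpha dx$ is given by \eqref{eq:intro}.

\begin{proposition}\label{prop:trans}
The Helmholtz operator $H$ of $\Delta^\alpha$ satisfies
\begin{equation}\label{eq:dalpha}
\int\tilde h\cdot H(h)\,dx=\int d\alpha(u'h,u'\tilde h,D_1u,\ldots,D_nu)\,dx .
\end{equation}
If $u$ is invariant under $\pr X$, then $X$ is a symmetry of $\Delta^\alpha$ and generates a conservation law.
\end{proposition}

\begin{proof}
Evaluate $u$ on the sections $z+sh+t\tilde h$, and let $\beta$ be the pullback of $\alpha$ by the resulting function of $(s,t,x)$. The left-hand side of \eqref{eq:dalpha} is
$$
\int\big(\partial_s\,\beta(\partial_t,\partial_1,\ldots,\partial_n)-\partial_t\,\beta(\partial_s,\partial_1,\ldots,\partial_n)\big)\,dx
$$
at $s=t=0$. The integrand differs from $d\beta(\partial_s,\partial_t,\partial_1,\ldots,\partial_n)$ by $x$-derivatives of compactly supported functions, which proves \eqref{eq:dalpha}.

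If $u$ is invariant, then $u'(Q_X)=-X^aD_au$. Since $\alpha$ is alternating, $\theta(Q_X)=0$, so $Q_X\cdot\theta^*(1)$ is a divergence. Since $d\alpha$ is alternating, \eqref{eq:dalpha} gives \eqref{eq:HQ}.
\end{proof}

To see that \eqref{eq:dalpha} can be nonzero we use two lemmas. The first is a classical property of total Jacobians (cf.\ \cite{BCO}), and we include a proof.

\begin{lemma}\label{lem:jac}
If $du_1,\ldots,du_n$ are pointwise independent, then $\det(D_au_i)\neq0$ on a dense open set.
\end{lemma}

\begin{proof}
Otherwise $(D_au_i)$ has constant rank $r<n$ on some open set. After shrinking and renumbering, its first $r$ columns are independent and $D_au_{r+1}=\sum_{i\le r}\lambda_iD_au_i$. Then $\theta=du_{r+1}-\sum_{i\le r}\lambda_idu_i$ is a nowhere vanishing contact form. Locally there is a nowhere vanishing total vector field $V$ with $Vu_i=0$ for all $i$. The form $\Lie_V\theta=-\sum_{i\le r}V(\lambda_i)du_i$ is contact, so it is zero by the independence of the columns. But $V\circ\theta\neq0$, as its principal symbol shows.
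\end{proof}

\begin{lemma}\label{lem:parity}
Suppose that on some open set $u^*d\alpha=P\wedge\theta\wedge du_1\wedge\cdots\wedge du_n$, where $J=\det(D_au_i)\neq0$, and $P,\theta$ are contact forms with nonzero principal symbols and orders of opposite parity. Then $\Delta^\alpha$ is not locally variational.
\end{lemma}

\begin{proof}
By \eqref{eq:dalpha}, $H=\theta^*JP-P^*J\theta$. Because of the parities, its principal symbol is
$\pm J(\sigma_P\otimes\sigma_\theta+\sigma_\theta\otimes\sigma_P)\neq0$.
\end{proof}

\subsection{Takens' question}
Let $\Gamma$ be any Lie algebra of vector fields on $Y$, of finite or infinite dimension. A \emph{differential invariant} is a function on an open subset of some $J^kY$ that is annihilated by $\pr\Gamma$.

\begin{definition}
We say that $\Gamma$ has the \emph{Takens property} if the following holds for every source form $\Delta$, of any order and on any open set: if each $X\in\Gamma$ is a symmetry of $\Delta$ and generates a conservation law, then $\Delta$ is locally variational.
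\end{definition}

\begin{theorem}\label{thm:takens}
The Lie algebra $\Gamma$ has the Takens property if and only if no open set carries $n+1$ differential invariants with independent differentials.
\end{theorem}

\begin{proof}
Suppose that the property fails for $\Delta$. By \eqref{eq:HQ}, some row $\theta$ of $H_\Delta$ is a nonzero contact form that annihilates $\pr\Gamma$. Restrict to an open set where $\theta$ has constant order and nonzero principal symbol. The contact forms $D_1^j\circ\theta$, $0\le j\le n$, also annihilate $\pr\Gamma$, and they are pointwise independent because their orders differ. On a smaller open subset of some $J^kY$, the fields $\pr X$ therefore span an involutive subbundle of corank at least $n+1$. The Frobenius theorem gives $n+1$ independent invariants.

Conversely, let $u_0,\ldots,u_n$ be independent invariants. By Lemma~\ref{lem:jac}, on some open set there are total vector fields $V_1,\ldots,V_n$ (the Tresse derivatives) with $V_iu_j=\delta_{ij}$ for $1\le i,j\le n$. Set
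\begin{equation}\label{eq:theta}
\lambda_i=V_iu_0,\qquad \theta=du_0-\sum_{i=1}^n\lambda_i\,du_i .
\end{equation}
Then $\theta$ is a nonzero contact form. For $X\in\Gamma$, the form $\Lie_{\pr X}\theta=-\sum \pr X(\lambda_i)\,du_i$ is contact, hence zero, so the $\lambda_i$ are invariants. Moreover
\begin{equation}\label{eq:dlambda}
V_1\circ\theta=i_{V_1}d\theta\equiv d\lambda_1 \pmod{du_1,\ldots,du_n}.
\end{equation}
Take $u=(\lambda_1,u_0,\ldots,u_n)$ and $\alpha=\lambda_1\,du_0\wedge\cdots\wedge du_n$, viewed as a form on $\RR^{n+2}$. By Proposition~\ref{prop:trans}, each $X\in\Gamma$ is a symmetry of $\Delta^\alpha$ and generates a conservation law. By Lemma~\ref{lem:parity} with $P=V_1\circ\theta$, the source form $\Delta^\alpha$ is not locally variational.
\end{proof}

\begin{example}
No finite-dimensional Lie algebra has the Takens property, since $\dim J^kY\to\infty$. The algebra of all vector fields on $M$, acting on $m$ scalar fields, has it if and only if $m\le n$. Indeed, the $m$ fields are invariants, and for $m\le n$ every invariant is locally a function of them on the dense set of jets of submersions.
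\end{example}

\section{Linear theory for metrics}\label{sec:linear}

From now on $n\ge2$, manifolds are oriented, and $Y$ is the bundle of metrics of a fixed signature. Let $\eta$ be the flat model on $\RR^n$, and let $G=SO(\eta)$, with Lie algebra $\mathfrak g$.

\subsection{Normal jets}
For $k\geq2$, let $\NN_k$ be the space of symmetric $2$-tensors $\nu$ on $\RR^n$ that are homogeneous polynomials of degree $k$ and satisfy $\nu_{ab}x^b=0$. Set $\JJ^r=\NN_2\times\cdots\times\NN_r$, and let $\JJ$ be the inverse limit. In the normal coordinates of an oriented orthonormal frame $e$, a metric $g$ has Taylor series $\eta+y_2+y_3+\cdots$. This defines $y_g(e)\in\JJ$, and every point of $\JJ^r$ arises in this way.

A \emph{natural tensor} is a smooth $G$-equivariant tensor-valued function on some $\JJ^r$, see \cite{Ep}. The polynomial ones are the linear combinations of contractions of the curvature, its covariant derivatives, the metric and the volume form. A \emph{natural operator} is a linear operator $h\mapsto\sum P_k\cdot\nabla^kh$ on symmetric $2$-tensors whose coefficients $P_k$ are natural tensors.

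We give the coordinates on $\NN_k$, and their differentials, \emph{weight} $k$, so that weight counts derivatives of the metric. We write $s\cdot y=(s^ky_k)$, and let $Z=\sum k\,y_k\partial_{y_k}$ be the generator of this action.

Covariant differentiation acts on functions on $\JJ$ by derivations $\nabla_1,\ldots,\nabla_n$ that raise the weight by one. For $\ell\in\NN_k^*$,
\begin{equation}\label{eq:nabla}
\nabla_a\ell=\partial_a\ell+(\text{a polynomial in }y_2,\ldots,y_{k-1}),\qquad \partial_a\ell\in\NN_{k+1}^* .
\end{equation}

A variation $h$ of $g$ defines a tangent vector
$$
\dot y(h)=\tfrac{d}{dt}\big|_{0}\,y_{g+th}(e_t),
$$
where the frames $e_t$ are orthonormal for $g+th$ and $\dot e_0=-\frac12h^\sharp e$. Each component $\dot y_k$ is a natural operator with polynomial coefficients, and $\dot y(g)=-\frac12Z$.

At the flat metric, $\dot y_k$ has constant coefficients and is homogeneous of order $k$. Let $p_k(\xi,h)\in\NN_k$ be its symbol. Since $\dot y_k(\nu)=\nu$ for $\nu\in\NN_k$, the vectors $p_k(\xi,h)$ span $\NN_k$. Linearizing \eqref{eq:nabla} gives
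\begin{equation}\label{eq:symbol}
(\partial_a\ell)(p_{k+1}(\xi,h))=\xi_a\,\ell(p_k(\xi,h)).
\end{equation}
In particular, $X^a\partial_a$ is injective on $\NN_k^*\otimes\CC$ for every nonzero $X\in\CC^n$.

We call a natural operator $P$ \emph{gauge-invariant} if $P(\Lie_Xg)=0$ for all $g$ and $X$.

\begin{lemma}\label{lem:forms}
The formula $P(h)=\theta(\dot y(h))$ identifies gauge-invariant natural operators with the equivariant tensor-valued $1$-forms $\theta$ on $\JJ$ that vanish on $\nabla_1,\ldots,\nabla_n$ and on the generators of the $\mathfrak g$-action.
\end{lemma}

\begin{proof}
Given $P$, define $\theta_y(\nu)$ to be the value of $P(\nu)$ at the origin, for the metric $\eta+y$. This is an equivariant $1$-form. The normal chart of $g+th$ at $e_t$ pulls this metric back to one with Taylor series $\eta+y_{g+th}(e_t)$. Differentiating at $t=0$ gives an equality of jets $h+\Lie_Xg=\dot y(h)$, for some $X$. Hence $P(h)=\theta(\dot y(h))$. This relation determines $\theta$, because $\dot y(\nu)=\nu$ for $\nu\in\bigoplus\NN_k$.

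By naturality of $y_g$, the vector $\dot y(\Lie_Xg)$ is the sum of $X^a\nabla_a$ and the generator given by the skew part of $\nabla X$. At a point, $X$ and this skew part are arbitrary. So gauge invariance is equivalent to the stated vanishing conditions.
\end{proof}

\subsection{Skew lifts}
For $\alpha\in\Omega^{n+1}(\JJ)$ we set
$$
\theta_\alpha=\alpha(\,\cdot\,,\nabla_1,\ldots,\nabla_n)\in\Omega^1(\JJ).
$$
This is the skew map of $\alpha$, taken modulo the $n$-forms that vanish on $\nabla_1\wedge\cdots\wedge\nabla_n$. Where the $\nabla_a$ are independent, a $1$-form has such a skew lift exactly when it annihilates them. They do become dependent, and at the flat jet they all vanish. The next result shows that this causes no obstruction.

\begin{proposition}\label{prop:lift}
If $\theta\in\Omega^1(\JJ)$ satisfies $\theta(\nabla_a)=0$ for all $a$, then $\theta=\theta_\alpha$ for some $\alpha\in\Omega^{n+1}(\JJ)$. If $\theta$ is polynomial, $\alpha$ can be chosen polynomial.
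\end{proposition}

\begin{proof}
We use the following theorem of Buchsbaum and Rim \cite{BR}, see also \cite[Thm.~A2.10]{Ei}. Let $B$ be an $n\times m$ matrix over a polynomial ring, with $m>n$, whose maximal minors define a complex variety of codimension at least $m-n+1$. Then the relations among the columns of $B$ are generated by those that Cramer's rule gives for the sets of $n+1$ columns.

Choose $r$ so that $\theta$ is defined on $\JJ^r$ and $m=\dim\JJ^r>n$. Write $\theta=\sum\theta_i\,d\ell_i$, where $\ell_1,\ldots,\ell_m$ are linear coordinates. Then $(\theta_i)$ is a relation among the columns of $B=(\nabla_a\ell_i)$, a matrix of polynomials on $\JJ^{r+1}$. The Cramer relations are the forms $\theta_\alpha$ with $\alpha=d\ell_{i_0}\wedge\cdots\wedge d\ell_{i_n}$.

The matrix $B$ has rank less than $n$ at a complex point if and only if $X^a\nabla_a\ell_i=0$ there, for all $i$ and some $X\neq0$. Fix $X$. By \eqref{eq:nabla} and the injectivity of $X^a\partial_a$, once $y_2,\ldots,y_k$ are given, the equations with $\ell\in\NN_k^*$ confine $y_{k+1}$ to an affine subspace of codimension $\dim\NN_k$. So for fixed $X$ the solutions have codimension $m$. As $[X]$ varies in $\CC P^{n-1}$, they sweep out a set of codimension at least $m-n+1$. This proves the polynomial case.

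The ring of germs of smooth functions is flat over the ring of analytic germs \cite[Ch.~VI]{Ma}, hence over the polynomial ring. So a smooth relation is locally a combination of Cramer relations with smooth coefficients. A partition of unity on $\JJ^{r+1}$ completes the proof.
\end{proof}

For a function or form on $\JJ$, a subscript $s$ denotes its pullback by $y\mapsto s\cdot y$. Each $d\ell$ has weight at least two, and each $\nabla_a$ adds one. Therefore
\begin{equation}\label{eq:order}
(\theta_\alpha)_s=O(s^{3n+2})\quad\text{as } s\to0,
\end{equation}
locally uniformly with all derivatives.

\section{Conserved tensors}\label{sec:conserved}

For a natural symmetric $2$-tensor $T$ we write $\tau_g(h)=\int\langle T,h\rangle\vol_g$, and we denote by $\partial_h$ the derivative with respect to $g$ in the direction $h$. Adjoints and $\EL$ are now taken with respect to $\vol_g$. The Helmholtz operator becomes the skew-adjoint natural operator $H_T$ given by
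\begin{equation}\label{eq:HT}
\int\langle H_T(h),\tilde h\rangle\vol=(\partial_h\tau)(\tilde h)-(\partial_{\tilde h}\tau)(h).
\end{equation}

By naturality, every vector field on $M$ is a symmetry. If $T$ is conserved, each of them generates a conservation law, as $T^{ab}\nabla_aX_b=\nabla_a(T^{ab}X_b)$. So by \eqref{eq:HQ} \emph{the operator $H_T$ is gauge-invariant}. We denote by $\Theta_T=(\Theta_T^{ab})$ the corresponding $1$-form on $\JJ$.

\begin{definition}
A form $\alpha\in\Omega^{n+1}(\JJ)$ is \emph{admissible} if $\theta_\alpha$ is $G$-invariant and vanishes on the generators of the $\mathfrak g$-action. Its \emph{transgression} is the natural symmetric tensor $T^\alpha$ defined by
$$
\int\langle T^\alpha,h\rangle\vol=\int\alpha(\dot y(h),\nabla_1y,\ldots,\nabla_ny)\vol .
$$
\end{definition}

Apart from invariance, admissibility is a pointwise linear condition on $\alpha$. By Lemma~\ref{lem:forms} the integrand vanishes for $h=\Lie_Xg$, so $T^\alpha$ is conserved. For natural scalars $f,u_0,\ldots,u_n$, the form $f\,du_0\wedge\cdots\wedge du_n$ is admissible, and $T^\alpha$ is its transgression in the sense of Section~\ref{sec:skew}.

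\begin{theorem}\label{thm:main}
Let $T$ be a natural symmetric $2$-tensor of any order. Then $T$ is conserved if and only if
\begin{equation}\label{eq:main}
T=T_0+T^\alpha,
\end{equation}
where $T_0$ is natural and locally variational, and $\alpha$ is admissible. In this case:
\begin{itemize}
\item[(a)] there is exactly one pair of tensors $(T_0,T^\alpha)$ as in \eqref{eq:main} with $\EL(\tr T^\alpha)=0$;
\item[(b)] if $T$ is polynomial, so are these two tensors, and $\alpha$ can be chosen polynomial and $G$-invariant.
\end{itemize}
\end{theorem}

By a theorem of Anderson \cite{An}, recalled in \cite[Sec.~2]{AP12}, we have $T_0=\EL(L)+C$. Here $L$ is a natural Lagrangian, and $C$ is a generalized Cotton tensor, which can occur only for $n\equiv3\pmod 4$. So the conserved tensors are exactly the sums
$$
\EL(L)+C+T^\alpha .
$$

We prepare the proof with two lemmas on rescaling. The first is Cartan's formula for the dilations of $g$. It is a form of the Vainberg--Tonti homotopy \cite[Sec.~5.4]{Ol}, and the use of the trace as a Lagrangian goes back to \cite{Ho,Lo}.

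Replacing $g$ by $s^{-2}g$ replaces $y_g$ by $s\cdot y_g$, so
\begin{equation}\label{eq:scaling}
\tau_{s^{-2}g}(s^{-2}h)=s^{-n}\int\langle T_s,h\rangle\vol_g .
\end{equation}
Hence $T_s$ is conserved if $T$ is, and $\Theta_{T_s}=(\Theta_T)_s$. In the same way, $(T^\alpha)_s$ is the tensor defined by the $1$-form $(\theta_\alpha)_s$.

\begin{lemma}\label{lem:cartan}
For any natural symmetric $2$-tensor $T$,
$$
(n-Z)T=2\,\EL(\tr T)+2H_T(g).
$$
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:scaling} at $s=1$ gives
$$
\int\langle(n-Z)T,h\rangle\vol=2(\partial_g\tau)(h)+2\tau(h).
$$
Varying $\int\tr T\vol=\tau_g(g)$ gives $\int\langle\EL(\tr T),h\rangle\vol=(\partial_h\tau)(g)+\tau(h)$. By \eqref{eq:HT}, $\int\langle H_T(g),h\rangle\vol=(\partial_g\tau)(h)-(\partial_h\tau)(g)$. Now add the last two identities.
\end{proof}

\begin{lemma}\label{lem:solve}
A conserved tensor can be written as $T=T^{(n)}+(n-Z)S$, where $S$ and $T^{(n)}$ are conserved and $T^{(n)}$ is a homogeneous polynomial of weight $n$. If $T$ is polynomial, so is $S$.
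\end{lemma}

\begin{proof}
By Taylor's formula, $T_s=\sum_{w\le n}s^wT^{(w)}+s^{n+1}\rho(s)$, where $T^{(w)}$ is a homogeneous polynomial of weight $w$ and $\rho$ is smooth in $(s,y)$. Since $T_s$ is conserved for all $s>0$, so are the $T^{(w)}$ and $\rho(s)$. From $Z(T_s)=s\,\partial_sT_s$ we get $(Z-n)\rho=\partial_s(s\rho)$. So we can take
\[
S=\sum_{w<n}\frac{T^{(w)}}{n-w}-\int_0^1\rho(s)\,ds .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Natural, locally variational tensors are conserved \cite[Sec.~3]{AP12}, and so are transgressions. For the converse, let $T$ be conserved. The two lemmas give
$$
T=T^{(n)}+2\,\EL(\tr S)+2H_S(g).
$$
The components of $\Theta_{T^{(n)}}$ are homogeneous of weight $n$. By Proposition~\ref{prop:lift} they satisfy \eqref{eq:order}, so they vanish. Thus $T_0=T^{(n)}+2\,\EL(\tr S)$ is locally variational.

Since $H_S$ is skew-adjoint,
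$$
\int\langle2H_S(g),h\rangle\vol=-2\int\tr H_S(h)\vol=\int\theta(\dot y(h))\vol,\qquad\theta=-2\tr\Theta_S .
$$
The form $\theta$ is invariant, and it vanishes on the $\nabla_a$ and on the generators of $\mathfrak g$. By Proposition~\ref{prop:lift}, $\theta=\theta_\alpha$ for an admissible $\alpha$. This gives \eqref{eq:main}, with
\begin{equation}\label{eq:canonical}
T^\alpha=2H_S(g)=-\Theta_S(Z).
\end{equation}

For (a), skew-adjointness shows that $\tr T^\alpha=2\langle H_S(g),g\rangle$ is a divergence. Two splittings as in (a) differ by a locally variational transgression $T^\beta$ with $\EL(\tr T^\beta)=0$. By Lemma~\ref{lem:cartan}, $T^\beta$ is homogeneous of weight $n$. By \eqref{eq:order} it is zero.

For (b), the tensor $S$ and the form $\theta$ are polynomial. The map $\alpha\mapsto\theta_\alpha$ is equivariant, and the polynomial forms of a given weight make up a finite-dimensional, completely reducible $G$-module. So the invariant form $\theta$ has an invariant polynomial preimage.
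\end{proof}

The second summand cannot be seen on symmetric metrics, nor in the first $n$ orders of the weak-field expansion.

\begin{corollary}
Let $T=T_0+T^\alpha$ be the splitting in Theorem~\ref{thm:main}(a).
\begin{itemize}
\item[(a)] We have $T=T_0$ on every connected manifold with a nonzero Killing field.
\item[(b)] The difference $T-T_0$ vanishes to order at least $n+1$ at the flat jet.
\end{itemize}
\end{corollary}

\begin{proof}
Let $P=\theta_\alpha\circ\dot y$. Varying $g$ in $P(\Lie_Xg)=0$ gives
$$
(\partial_hP)(\Lie_Xg)+P(\Lie_Xh)=0 .
$$
If $X$ is a Killing field, then $P\circ\Lie_X=0$. On the dense set where $X\neq0$, every germ is of the form $\Lie_Xh$. So $P=0$ for this metric, and (a) follows.

By \eqref{eq:canonical} and Proposition~\ref{prop:lift}, each component of $T^\alpha$ is the value of an $(n+1)$-form on $Z,\nabla_1,\ldots,\nabla_n$. These $n+1$ vector fields vanish at $y=0$, which gives (b).
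\end{proof}

The second summand is needed in every dimension.

\begin{example}\label{ex:all}
Let $\square$ be the Laplacian. Put $u_i=\square^{i-1}\Scal$ for $1\le i\le n$, and $u_0=\square^n\Scal$. Their differentials are independent near the flat jet, since their linear parts are nonzero and have different weights. Consider
$$
\alpha=f\,du_0\wedge\cdots\wedge du_n,\qquad f=\det(\nabla u_0,\nabla u_2,\ldots,\nabla u_n).
$$
Then $T^\alpha$ is a polynomial conserved tensor. It contains two determinants, so it does not depend on the orientation.

In the notation of \eqref{eq:theta} we have $f=\lambda_1K$, where $K=\det(\nabla u_1,\ldots,\nabla u_n)$ has order at most $2n+1$, and $\theta$ has order $2n+2$. By \eqref{eq:dlambda}, modulo $du_1,\ldots,du_n$ the form $df$ equals $K\,V_1\circ\theta$ plus a contact form of order at most $2n+1$. Lemma~\ref{lem:parity} applies, with orders $2n+3$ and $2n+2$. So $T^\alpha$ is not locally variational.
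\end{example}

\section{The number of covariant derivatives}\label{sec:threshold}

We now determine how many covariant derivatives a non-variational conserved tensor must contain.

\begin{definition}
Assign \emph{excess} $k-2$ to the coordinates on $\NN_k$ and to their differentials. A function or form on $\JJ$ has \emph{excess at most $w$} if it is polynomial in $y_3,y_4,\ldots$, with coefficients smooth in $y_2$, and each term has total excess at most $w$.
\end{definition}

The tensor $y_k$ is linear in $\nabla^{k-2}R$ up to terms of lower excess. So the natural tensors of excess at most $w$ are the sums of terms
$$
F(R)\cdot\nabla^{k_1}R\cdots\nabla^{k_j}R,\qquad k_1+\cdots+k_j\le w,
$$
with $F$ smooth. Note that $\partial_a$ raises the excess by one, while $\nabla_a-\partial_a$ does not raise it.

\begin{theorem}\label{thm:threshold}
A conserved tensor is locally variational if it has excess at most $n+1$, or if it is polynomial of weight at most $3n+3$. For $n\ge4$ there are polynomial conserved tensors of excess $n+2$ that are not locally variational.
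\end{theorem}

We begin with two properties of $\Theta_T$.

\begin{lemma}\label{lem:excess}
If $T$ is conserved and has excess at most $w$, then $\Theta_T$ has excess at most $w$, and $\Lie_{\nabla_a}\Theta_T^{ab}=0$.
\end{lemma}

\begin{proof}
Consider the class of natural operators $\sum P_k\cdot\nabla^k$ in which each $P_k$ has excess at most $w+2-k$. By the Leibniz rule it is closed under adjoints. The coefficient of $\nabla^jh$ in $\dot y_k(h)$ has weight $k-j$, hence excess at most $k-j$. The linearization of $T\vol$ is $dT(\dot y(h))$ plus contractions of $T\otimes h$, so it lies in this class. Therefore $H_T$ does too. For $\nu\in\NN_l$ and the metric $\eta+y$, the value $\nabla^k\nu(0)$ is a polynomial of weight $k-l$ in $y$. So the coefficient of $dy_l$ in $\Theta_T$ has excess at most $w+2-l$, as claimed.

The adjoint of the identity $H_T(\Lie_Xg)=0$ is $\nabla_aH_T(h)^{ab}=0$. At a point where the $1$-jet of $h$ vanishes, variation commutes with $\nabla_a$, so this reads $(\Lie_{\nabla_a}\Theta_T^{ab})(\dot y(h))=0$. Such $h$ produce all tangent vectors to each $\JJ^r$.
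\end{proof}

The key estimate concerns the linear parts $\partial_a$.

\begin{lemma}\label{lem:count}
Let $\vartheta^{ab}=\vartheta^{ba}$ be $1$-forms on $\JJ$, not all zero and homogeneous of excess $v$, whose coefficients are homogeneous polynomials of degree $d-1$ in $y_3,y_4,\ldots$. If
$$
\vartheta^{ab}(\partial_c)=0\quad\text{and}\quad\Lie_{\partial_a}\vartheta^{ab}=0,
$$
then $d\ge n+1$ and $v\ge d+1$.
\end{lemma}

\begin{proof}
Polarize the coefficients, so that $\vartheta$ becomes a $d$-linear function. Evaluate it on the points $q_j=(p_k(\xi_j,h_j))_k\in\JJ$, $1\le j\le d$. Let $\Phi_j$ be the value obtained with $q_j$ in the $1$-form slot and the other points in the coefficient slots. By homogeneity in $\xi$, such points span each $\JJ^r$. So we can fix the $h_j$ in such a way that $\Phi=\Phi_1$ is a nonzero polynomial in $\xi_1,\ldots,\xi_d$.

This polynomial is homogeneous of degree $2d+v$. It vanishes to order at least two along $\xi_1=0$, and to order at least three along $\xi_j=0$ for $j\ge2$. Put $\xi_0=-(\xi_1+\cdots+\xi_d)$. By \eqref{eq:symbol}, the hypotheses become
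$$
\sum_{j=1}^d\Phi_j^{ab}\,\xi_j=0,\qquad (\xi_0)_a\Phi^{ab}=0 .
$$
If $d\le n$, generic $\xi_1,\ldots,\xi_d$ are independent, and the first identity gives $\Phi=0$. So $d\ge n+1$.

The second identity implies that $\Phi$ vanishes to order at least two along $\xi_0=0$. To see this, expand $\Phi$ in $\xi_0$, with $\xi_2,\ldots,\xi_d$ fixed. The constant term is annihilated by every $\xi_0$, so it is zero. The linear term is $A^{abc}(\xi_0)_c$, with $A$ symmetric in $a,b$ and skew in $a,c$, so it is zero as well.

Now choose $\xi_1,\ldots,\xi_d$ generic, so that $\Phi\neq0$ there and any $n$ of $\xi_0,\ldots,\xi_d$ are independent. Consider the vector space
$$
\Lambda=\{t\in\RR^{d+1}\;|\;t_0\xi_0+\cdots+t_d\xi_d=0\}.
$$
Any $d-1$ of the $\xi_j$ span, so any two of the coordinates $t_j$ are linearly independent on $\Lambda$. The polynomial $\Phi(t_1\xi_1,\ldots,t_d\xi_d)$ on $\Lambda$ is nonzero at $(1,\ldots,1)$. It is divisible by each of the pairwise coprime factors $t_0^2,t_1^2,t_2^3,\ldots,t_d^3$. Hence $2d+v\ge4+3(d-1)$, that is, $v\ge d+1$.
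\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Suppose that $T$ has excess at most $w$ and $\Theta_T\ne0$. Let $\Theta$ be the part of $\Theta_T$ of highest excess $v$. By Lemmas~\ref{lem:forms} and~\ref{lem:excess}, we have $v\le w$, $\Theta^{ab}(\partial_c)=0$ and $\Lie_{\partial_a}\Theta^{ab}=0$.

Let $d-1$ be the lowest degree in $y_3,y_4,\ldots$ that occurs in the coefficients of $\Theta$. In the part of that degree, freeze $y_2$ at a value $y_2^0$ for which the result $\vartheta$ is nonzero. Then $\vartheta$ is the lowest term in the Taylor expansion of $\Theta$ at $(y_2^0,0,0,\ldots)$. The $\partial_a$ are linear vector fields in coordinates centred at this point, so $\vartheta$ satisfies the same two identities.

Lemma~\ref{lem:count} now gives $w\ge v\ge n+2$. If $T$ is polynomial, then $\Theta_T$, and hence $T$, has a term of weight at least $2d+v\ge3n+4$. Example~\ref{ex:sharp} below completes the proof.
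\end{proof}

\begin{example}\label{ex:sharp}
Let $n\ge4$, and view the Weyl tensor $W$ as an endomorphism of $2$-forms. Let $u=(u_0,\ldots,u_{n+1}):\NN_2\to\RR^{n+2}$ have components
$$
\tr\Ric,\;\tr\Ric^2,\;\ldots,\;\tr\Ric^n,\;\tr W^2,\;\tr W^3 ,
$$
and let $\alpha=u_{n+1}\,du_0\wedge\cdots\wedge du_n$. The form $\theta_\alpha$ involves only $dy_2$ and has excess $n$. Integrating by parts twice, we see that $T^\alpha$ has excess at most $n+2$.

Choose $y_2$ as follows. The Ricci endomorphism is diagonal, with distinct eigenvalues $r_j$. The Weyl tensor is diagonal in the basis $e_a\wedge e_b$. It has distinct eigenvalues $\mu_1,\mu_2,\mu_3$, with sum zero, on the three pairs of complementary coordinate planes of $\RR^4$, and it vanishes on the other coordinate planes. Since $\Ric$ and $W$ vary independently, $du$ is onto at $y_2$.

Let $\xi=e^1$, $h=e^2\otimes e^2$ and $\tilde h=e^3\otimes e^3$. The vectors $p_2(\xi,h)$ and $p_2(\xi,\tilde h)$ change only the sectional curvatures of $e_1\wedge e_2$ and $e_1\wedge e_3$, respectively. On them, the ratio of $d\tr\Ric^2$ to $d\tr\Ric$ is $r_1+r_2$ and $r_1+r_3$. So their images under $du$ are independent. Complete these images to a basis of $\RR^{n+2}$ by vectors $du(p_2(\xi_i,h_i))$, $1\le i\le n$. After a small perturbation the $\xi_i$ are independent.

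Set $y_3=\sum_ip_3(\xi_i,h_i)$, so that $\nabla_ay_2=\sum_i(\xi_i)_a\,p_2(\xi_i,h_i)$. By \eqref{eq:dalpha}, the fourth-order symbol of $H_{T^\alpha}$ at this jet takes the value
$$
\pm\det\big(du(p_2(\xi,h)),\,du(p_2(\xi,\tilde h)),\,\nabla_1u,\ldots,\nabla_nu\big)\neq0 .
$$
So $T^\alpha$ is not locally variational.
\end{example}

\begin{remark}
For tensors defined on all jets, Theorem~\ref{thm:threshold} contains the local variationality of third-order conserved tensors proved in \cite{AP12}. Indeed, if $T$ has order three, the terms in $y_4$ of $\nabla_aT^{ab}=0$ say that the derivative of $T^{ab}$ along $p_3(\xi,h)$ is annihilated by $\xi_a$. The $n$-th derivative along $p_3(\xi_1,h_1),\ldots,p_3(\xi_n,h_n)$ is then annihilated by every $\xi_i$. It vanishes when the $\xi_i$ are independent, hence always. So $T$ is polynomial in $y_3$, of excess at most $n-1$.
\end{remark}

\end{document}
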